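\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Zam}{Remark}[section]
\newtheorem{Hyp}{Conjecture}[section]
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ex}{\mathbf{E}\,}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\KK}{\overline{K}}
\newcommand{\cn}[1]{\langle #1\rangle}
\newcommand{\sums}{\mathop{{\sum}^*}}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\begin{document}
\title{The Bourgain--Kontorovich theorem for varying alphabets\\ and prescribed partial quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
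The Bourgain--Kontorovich theorem concerns continued fractions whose matrices form a semigroup. We remove this structure: the set of allowed partial quotients may change arbitrarily from one position to the next, and may depend on a bounded memory. If the partial quotients are bounded and $N^{8/5+\epsilon}$ of the allowed fractions have denominator at most $N$, then these denominators make up a positive proportion of $[1,N]$. For a fixed alphabet of dimension greater than $3/4$, a positive proportion of the partial quotients can be prescribed, in arbitrary positions. For example, almost every $d\le N$ satisfies Zaremba's conjecture with $A=5$ even after any $0.015\log N$ partial quotients have been fixed in advance.

Bibliography: 23 titles.
\end{abstract}

\section{Introduction}
For a word $w=(a_1,\ldots,a_k)$ of positive integers (digits), let $\cn{w}$ be its continuant, that is, the denominator of the continued fraction $[a_1,\ldots,a_k]$. Given a finite alphabet $\A$ with $|\A|\ge2$, let $F_\A(N)$ be the number of words over $\A$ with $\cn w\le N$, and let $\D_\A(N)$ be the set of their continuants. Write $\delta_\A$ for the Hausdorff dimension of the set of infinite continued fractions with digits in $\A$. By Hensley's theorem (\cite{Hen}; see \cite{BK,FK} for general alphabets),
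\begin{equation}\label{hensley}
F_\A(N)\asymp N^{2\delta_\A}.
\end{equation}

\begin{Hyp}[Zaremba \cite{Zar}]
For $\A=\{1,\ldots,5\}$ the set $\D_\A(N)$ contains every positive integer up to $N$.
\end{Hyp}

Bourgain and Kontorovich \cite{BK} proved that $\#\D_\A(N)\gg N$ for $\delta_\A>307/312$, and that almost all integers are denominators for $\A=\{1,\ldots,50\}$. Frolenkov and Kan found an elementary proof of the following statement, which applies to $\{1,\ldots,13\}$.

\begin{Th}[\cite{FK}]\label{old}
If $\delta_\A>1-\frac1{9+\sqrt{61}}=0.9405\ldots$, then $\#\D_\A(N)\gg N$.
\end{Th}

\begin{Zam}
The threshold was lowered to $5/6$ in \cite{FK2}, and then by Kan, in several steps, to $0.7748\ldots$ \cite{Kan}. For $\delta_\A>5/6$ Huang \cite{Huang} obtained almost all integers that pass the congruence conditions, and Magee, Oh and Winter \cite{MOW} saved a power of $N$ in the number of exceptions. Recent preprints of Shkredov \cite{Shk} and Zhang \cite{Zhang} announce Zaremba's conjecture with a very large constant in place of $5$.
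\end{Zam}

In the work descending from \cite{BK} the same restriction is imposed all along the word. The matrices then form a semigroup, and every part of the word carries the same entropy. This remains so for periodic restrictions such as those of \cite{CKP}. Our purpose is to show that no such regularity is needed.

A \emph{system of restrictions} of type $(A,R)$ consists of a set of at most $R$ states, an initial state $s_0$, nonempty alphabets $\A_i(s)\subseteq\{1,\ldots,A\}$ given for every position $i\ge1$ and every state $s$, and transition maps $\sigma_i$. A word $(a_1,\ldots,a_k)$ is \emph{admissible} if
$$a_i\in\A_i(s_{i-1}),\quad\text{where}\quad s_i=\sigma_i(s_{i-1},a_i),\qquad i=1,\ldots,k.$$
The dependence on $i$ is arbitrary. For $R=1$ this is simply a sequence of alphabets, any number of which may consist of one letter. Let $F(N)$ be the number of admissible words with $\cn w\le N$, and $\D(N)$ the set of their continuants. Our main result is the following.

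\begin{Th}\label{main}
Let $A,R$ and $\epsilon>0$ be given. For every system of type $(A,R)$ and every $N$ such that
\begin{equation}\label{cond}
F(N)\ge N^{8/5+\epsilon},
\end{equation}
one has $\#\D(N)\gg N$. More precisely, there is a residue class to a bounded modulus such that all but $O(N^{1-c})$ of its elements in $[N/2,N]$ are continuants of admissible words. These words can be taken to be rearrangements of a single word. The constant $c>0$, the modulus and the implied constants depend only on $A,R,\epsilon$.
\end{Th}

By \eqref{hensley}, Theorem \ref{old} is contained in the case $R=1$, $\A_i=\A$. Note that \eqref{cond} is required for one value of $N$ only. The second theorem is an analogue of Bourgain's result on primes with prescribed digits \cite{Bou}.

\begin{Th}\label{second}
Let $\A\subseteq\{1,\ldots,A\}$ and $\delta_\A>3/4$. There is $\kappa>0$ with the following property. Let $N$ be large, let $\PP$ be any set of at most $\kappa\log N$ positions, and let $c_i\in\{1,\ldots,A\}$, $i\in\PP$, be arbitrary. Put $\A_i=\{c_i\}$ for $i\in\PP$ and $\A_i=\A$ for $i\notin\PP$. Then $\#\D(N)\gg N$, and
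$$\#\D(N)=N+O(N^{1-c})\qquad\text{if}\quad 1,2\in\A.$$
The constants do not depend on $\PP$ or on the $c_i$. If $\delta_\A>4/5$, one may take any
\begin{equation}\label{kappa}
\kappa<\frac{2\delta_\A-8/5}{3\log A}.
\end{equation}
\end{Th}

\begin{Zam}
A word with continuant $\asymp N$ has $\asymp\log N$ digits, so a positive proportion of the digits is prescribed. The alphabets $\{1,\ldots,A\}$ with $A=4,5,13$ have dimensions $0.7889\ldots$, $0.8368\ldots$, $0.9445\ldots$ \cite{Jen}. Thus Theorem \ref{second} applies to $A=4$, and it allows $\kappa=0.015$ for $A=5$ and $\kappa=0.037$ for $A=13$. Its range of dimensions contains that of \cite{Kan}.
\end{Zam}

\begin{Zam}
The exponent in \eqref{cond} cannot be less than $1$, which corresponds to the conjectured threshold $\delta_\A>1/2$. We do not reach this value.
\end{Zam}

As in \cite{BK,FK}, we apply the circle method to an ensemble of words having a product structure. The new difficulty is that long parts of the word, including both of its ends, may be frozen. We therefore prove estimates for transfer operators which are multiplicative along the word. The final bounds then depend only on the total number of words, and not on where the freedom lies.

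Several ingredients are borrowed. Lemma \ref{block} uses the multiplicity method of Sarnak and Xue \cite{SX} and Gamburd \cite{Gam}; for Schottky groups this method was brought to the threshold $4/5$ by Calder\'on and Magee \cite{CM}. Lemma \ref{larget} is a form of the elementary volume bound in the fractal uncertainty principle, in a norm of Dolgopyat type. Lemmas \ref{minor} and \ref{minor2} develop the bilinear estimates of \cite{BK,FK2}, the second with the help of a height function as in Eskin and Margulis \cite{EM}.

\section{Notation}
We write $e(x)=\exp(2\pi ix)$ and $\KK=\max\{1,|K|\}$. The sum $\sum^*_a$ runs over the reduced residues modulo $q$, and $c_q(m)$ is Ramanujan's sum. The letter $\eta$ denotes a small fixed positive number, and $c$ denotes positive constants, not always the same. Implied constants may depend on all fixed parameters, except that $O(\eta)$ in an exponent is an absolute multiple of $\eta$. The norm of a matrix is its operator norm. All digits are at most $A$.

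For a word $w$ of length $k$ put
$$g_w=\prod_{i=1}^k\begin{pmatrix}0&1\\1&a_i\end{pmatrix}=\begin{pmatrix}*&b_w\\c_w&d_w\end{pmatrix},\qquad x_w=(c_w,d_w),\qquad y_w=(b_w,d_w)^t.$$
Here $d_w=\cn w$ is the largest entry, and
\begin{equation}\label{cont}
\cn{uv}=x_uy_v,\qquad \cn u\cn v\le\cn{uv}\le2\cn u\cn v,\qquad 2^{[k/2]}\le\cn w\le(A+1)^k.
\end{equation}
Matrices act by fractional linear maps. The function $j(g_w,z)=c_wz+d_w$ satisfies $j(gg',z)=j(g,g'z)j(g',z)$. For words of a given length the $x_w$ are distinct primitive vectors, and so are the $y_w$; the intervals $g_w[0,1]$ do not overlap and have length $\asymp\cn w^{-2}$. We identify a word with its matrix.

We use the large sieve in the following form. If $\nu$ is a finite measure on $\rr^2/\Z^2$ which gives mass at most $m$ to each square of side $1/M$, then
\begin{equation}\label{sieve}
\int\Bigl|\sum_{x\in\Z^2\cap[0,M]^2}\alpha(x)e(x\xi)\Bigr|^2d\nu(\xi)\ll mM^2\sum_x|\alpha(x)|^2.
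\end{equation}

\section{Counting matrices, and an application}
\begin{Le}\label{lattice}
{\rm(i)} A centrally symmetric convex set of area $V$ contains $\ll1+V/q$ pairwise non-proportional vectors of a plane lattice of covolume $q$.

{\rm(ii)} Let $G$ be a set of words of equal length with continuants at most $M$, $M\ge2$. For $z\in\rr^2\setminus\{0\}$ and $h\in SL_2(\rr)$,
$$\sum_{g\in G}\frac1{|gz|}\ll\frac{M\log M}{|z|},\qquad \sum_{g\in G}\frac1{\|hg^{\pm1}\|}\ll\frac{M\log M}{\|h\|},$$
with absolute constants.
\end{Le}
\begin{proof}
For (i), change signs so that the vectors lie in a half-plane, and order them by direction. Consecutive vectors span non-overlapping triangles of area at least $q/2$.

Let $\omega$ be a unit vector and $\lambda\ge1/M$. By (i), there are $\ll M\lambda$ primitive vectors $y$ with $|y|\le2M$ and $|y\cdot\omega|\le\lambda$. Hence
$$\sum_y\max\{|y\cdot\omega|,M^{-1}\}^{-1}\ll M\log M.$$
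We have $|g_w\omega|\ge\max\{|x_w\omega|,1/(2M)\}$, which gives the first bound. For the second, choose $\omega$ so that $|hy|\ge\|h\||y\cdot\omega|$ for all $y$. Apply this to the column $y_w$ of $g_w$, or to the column $\pm(d_w,-c_w)^t$ of $g_w^{-1}$, and use also $\|hg^{\pm1}\|\ge\|h\|/(2M)$.
\end{proof}

The \emph{level} of an irreducible representation of $SL_2(\Z/q)$ is the least divisor of $q$ through which it factors. The next lemma is well known.

\begin{Le}\label{dim}
An irreducible representation $\pi$ of level $q$ has dimension $\gg q^{1-\eta}$.
\end{Le}
\begin{proof}
The representation is a tensor product over the prime powers $p^r\,\|\,q$. Let $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The conjugates of $U^{p^{r-1}}$ generate the kernel of $SL_2(\Z/p^r)\to SL_2(\Z/p^{r-1})$. So some eigenvalue $\zeta$ of $\pi(U)$ is a primitive $q$-th root of unity. For $(s,q)=1$ the matrices $U$ and $U^{s^2}$ are conjugate, and so all the $\zeta^{s^2}$ are eigenvalues.
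\end{proof}

We need Haagerup's inequality \cite{Haa}, which extends to the virtually free group $SL_2(\Z)$ by \cite{Jol}. It says that convolution with a function $f$ supported on elements of word length at most $r$ has norm $\ll(1+r)^{O(1)}\|f\|_2$ on $\ell^2(SL_2(\Z))$. A word of even length with continuant at most $M$ is a product of $O(\log M)$ factors $U,U^t$. Therefore a set $G$ of such words satisfies
\begin{equation}\label{haag}
\|\text{convolution with }\mathbf 1_G\|^2\ll M^\eta|G|.
\end{equation}

\begin{Le}\label{block}
Let $G$ be a set of words of the same even length with continuants at most $M$, $M\ge2$. Let $\pi$ be an irreducible unitary representation of level $q\ge M^{1/\eta}$, and let $|\omega_g|\le1$. Then
$$\Bigl\|\sum_{g\in G}\omega_g\pi(g)\Bigr\|^2\ll_{A,\eta}M^{8/5+O(\eta)}|G|.$$
\end{Le}
\begin{proof}
We may assume that $|G|\ge M^{8/5}$, since otherwise the trivial bound suffices. Call the operator $T$. Let $n_k(h)$ be the number of representations
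$$h=g_1g_2^{-1}\cdots g_{2k-1}g_{2k}^{-1},\qquad g_i\in G.$$
Let $\Gamma(q)$ be the principal congruence subgroup. Computing a trace in the regular representation of $SL_2(\Z/q)$, we get
\begin{equation}\label{trace}
\dim\pi\cdot\|T\|^{2k}\le|SL_2(\Z/q)|\sum_{h\in\Gamma(q)}n_k(h).
\end{equation}
In this proof $C$ depends only on $A,\eta$. By \eqref{haag}, $n_k(1)\le(CM^\eta|G|)^k$. Applying Lemma \ref{lattice}(ii) once for each factor gives
$$n_k(h)\le(CM\log M)^{2k}\|h\|^{-1}.$$

Next we count $h\in\Gamma(q)\setminus\{1\}$ with $\|h\|\le Y$. There are none unless $Y\gg q$. The diagonal entries are $1$ modulo $q$ and their sum is $2$ modulo $q^2$, which leaves $\ll(Y/q)(1+Y/q^2)$ choices. If they are not both equal to $1$, the divisor bound leaves $\ll Y^\eta$ choices for the other two entries. If they are, there are $\ll Y/q$ choices. The count is therefore $\ll Y^\eta(Y^2/q^3+Y/q)$. Summing over dyadic $Y\ll(2M)^{2k}$, we obtain
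$$\sum_{h\in\Gamma(q)}n_k(h)\le\bigl(CM^{O(\eta)}\bigr)^k\Bigl(|G|^k+\frac{M^{4k}}{q^3}+\frac{M^{2k}}q\Bigr).$$
Choose $k$ by $M^{4(k-1)/5}<q\le M^{4k/5}$. Then $k\ge1/\eta$, and the last bracket is at most $3M^3|G|^k$. By \eqref{trace} and Lemma \ref{dim},
$$\|T\|^{2k}\ll q^{2+\eta}\bigl(CM^{O(\eta)}|G|\bigr)^kM^3\le\bigl(CM^{8/5+O(\eta)}|G|\bigr)^k.$$
It remains to take the $k$-th root.
\end{proof}

\section{The ensemble and the transfer operators}
Fix an even $\ell\ge4/\eta$. A \emph{block} is a word of length $\ell$. An \emph{ensemble} is a set of concatenations $\Omega=\Omega_1\Omega_2\cdots\Omega_n$, where each $\Omega_j$ is a nonempty set of blocks whose continuants lie in some interval $[B_j/4,B_j/2]$. By \eqref{cont}, $4^{1/\eta}\le B_j\ll1$. For an interval $I$ of indices put $\Omega_I=\prod_{j\in I}\Omega_j$ and $B_I=\prod_{j\in I}B_j$. Then
\begin{equation}\label{size}
B_I^{1-\eta}\le\cn w\le B_I\quad(w\in\Omega_I),\qquad|\Omega_I|\le B_I^2,
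\end{equation}
and even $\cn w\le B_I/2$ if $I$ is nonempty. Since the $B_j$ are bounded, we can cut out intervals with $B_I$ of any required order of magnitude. We shall use the following remark twice:
\begin{equation}\label{inj}
\text{if $B_I\le\sqrt q$, the vectors $ay_v$ with $(a,q)=1$, $v\in\Omega_I$ are distinct mod $q$.}
\end{equation}
Indeed, $ay_v\equiv a'y_{v'}$ implies $q\mid\det(y_v,y_{v'})$, and this determinant is less than $q$ in absolute value. So $v=v'$ and $a\equiv a'$.

Let $w$ be uniformly distributed on $\Omega$, and put
$$d=\cn w,\qquad p_0=\max_{Y>0}\Pb(Y<d\le2Y).$$
We say that $\Omega$ has \emph{size} $N$ if $\Pb(d\asymp N)\gg p_0$. In this case \eqref{size} gives
\begin{equation}\label{total}
N\ll B_{[1,n]}\ll N^{1+2\eta},\qquad p_0\gg1/\log N.
\end{equation}
A class $r$ modulo a fixed number $Q_0$ is \emph{frequent} if $\Pb(d\asymp N,\ d\equiv r)\gg p_0$. Every ensemble of size $N$ has a frequent class.

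Let $\HH_q$ be the space of functions on the primitive columns $y$ modulo $q$. Its $\ell^2$-norm is written $|\cdot|$, and $(\rho(g)f)(y)=f(gy)$. For an $\HH_q$-valued function $f(z)$, a real $t$ and a set of words $G$ put
$$(\LL_Gf)(z)=\sum_{g\in G}j(g,z)^{it}\rho(g)f(gz).$$
Then $\LL_{G'}\LL_G=\LL_{GG'}$. For $f_0(z)(y)=e(y_2/q)$ we have
\begin{equation}\label{link}
(\LL_Gf_0)(z)(y)=\sum_{u\in G}j(g_u,z)^{it}e(x_uy/q).
\end{equation}

Let $q_0$ be a large constant, to be chosen later, and $Q_0=q_0!$. Let $\Pi$ be the orthogonal projection of $\HH_q$ which averages over the primitive $y'\equiv y\pmod{(q,Q_0)}$. It commutes with $\rho$. Put $\HH_q^\sharp=\ker\Pi$ and $k_q=\Pi f_0$.

\begin{Le}\label{proj}
Every irreducible constituent of $\HH_q^\sharp$ has level greater than $q_0$. The function $k_q$ vanishes unless $q=q_1q_2$, where $q_1\mid Q_0$ and $q_2$ is squarefree and coprime to $Q_0$. In that case, if $a/q\equiv a_1/q_1+a_2/q_2\pmod 1$ is reduced,
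\begin{equation}\label{kq}
k_q(ay)=e\Bigl(\frac{a_1y_2}{q_1}\Bigr)\prod_{p\mid q_2}\frac{-1}{p^2-1}\ll q^{-2}.
\end{equation}
\end{Le}
\begin{proof}
The matrices congruent to $1$ modulo $(q,Q_0)$ act transitively on each set over which $\Pi$ averages. So a constituent of level at most $q_0$ lies in the range of $\Pi$.

The average defining $k_q$ splits over the prime powers $p^r\,\|\,q$. Let $p^s\,\|\,(q,Q_0)$. If $s=r$, there is no averaging. If $0<s<r$, the average is zero. If $s=0$, we average a character of order $p^r$ over all primitive vectors. This gives $-1/(p^2-1)$ for $r=1$ and zero for $r>1$.
\end{proof}

For $f$ holomorphic on the closed disc $|z-1|\le3/2$, write $f(z)=\sum_mf_m\bigl(\frac23(z-1)\bigr)^m$ and $\|f\|_*^2=\sum_m|f_m|^2$. This is the mean of $|f|^2$ over the boundary circle. By Cauchy's inequality,
\begin{equation}\label{eval}
\sum_y\max_{0\le z\le1}|f(z)(y)|^2\ll\|f\|_*^2.
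\end{equation}

\begin{Le}\label{hardy}
Let $G$ consist of nonempty words. Suppose that $\sum_{g\in G}\omega_g\rho(g)$ has norm at most $\sigma$ on $\HH_q^\sharp$ whenever $|\omega_g|\le1$. Then for $\HH_q^\sharp$-valued $f$ one has $\|\LL_Gf\|_*\le3e^{\pi|t|/2}\sigma\|f\|_*$.
\end{Le}
\begin{proof}
On the disc we have $\operatorname{Re}j(g,z)>0$ and $|gz-1|\le1$. Expand $f(gz)$ in its Taylor series. For fixed $z$, the coefficient of $\rho(g)f_m$ has modulus at most $e^{\pi|t|/2}(2/3)^m$. Now sum over $m$.
\end{proof}

\section{Estimates of trigonometric sums}
In this section and the next, $\Omega$ is an ensemble of size $N$. Put
$$T(a,q;t)=\Ex d^{it}e(ad/q),\qquad T^\sharp(a,q;t)=\Ex d^{it}\bigl(e(ad/q)-k_q(ay_w)\bigr).$$
By \eqref{link}, these are the values of $|\Omega|^{-1}\LL_\Omega f_0$ and $|\Omega|^{-1}\LL_\Omega(1-\Pi)f_0$ at $z=0$, $y=(0,a)^t$.

\begin{Le}\label{larget}
There is $T_0=T_0(A,\ell,\eta)$ such that for all $q$ and all $|t|\ge T_0$
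$$\sums_a|T(a,q;t)|^2\ll q^2t^2N^{2+11\eta}|\Omega|^{-2}.$$
\end{Le}
\begin{proof}
We use the norm $\|f\|_t^2=\int_0^1(|f|^2+t^{-2}|f'|^2)dz$, for which $\max|f|^2\ll|t|\|f\|_t^2$. Let $G=\Omega_I$, where $M=B_I$ satisfies $|t|^{1/2}\le M\ll|t|^{1/2}$. We claim that
\begin{equation}\label{window}
\|\LL_Gf\|_t\ll M^{1+2\eta}\|f\|_t.
\end{equation}

Put $\phi_g(z)=\log j(g,z)$. The numbers $\tau_g=\phi_g'(0)$ are distinct fractions with denominators at most $M$. The function $\phi_g'-\phi_{g'}'$ is monotone on $[0,1]$ and of size $\asymp|\tau_g-\tau_{g'}|$. By the first derivative test,
$$\int_0^1\Bigl|\sum_ge^{it\phi_g}\xi_g\Bigr|^2dz\ll\Bigl(1+\frac{M^2\log M}{|t|}\Bigr)\sum_g|\xi_g|^2\qquad(\xi_g\in\HH_q).$$
For functions $\xi_g(z)$ write $\xi_g(z)=\xi_g(0)+\int_0^z\xi_g'$. Minkowski's inequality then gives
\begin{equation}\label{ampl}
\int_0^1\Bigl|\sum_ge^{it\phi_g}\xi_g\Bigr|^2dz\ll\log M\sum_g\int_0^1\bigl(|\xi_g|^2+|\xi_g'|^2\bigr)dz.
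\end{equation}
Take $\xi_g(z)=\rho(g)f(gz)$. We have $(gz)'=j(g,z)^{-2}$, and the intervals $g[0,1]$ do not overlap. Hence
$$\sum_g\int|\xi_g|^2\ll M^2\int|f|^2,\qquad\sum_g\int|\xi_g'|^2\le M^{-2+2\eta}\int|f'|^2\le M^{2+2\eta}\|f\|_t^2.$$
This bounds $\int|\LL_Gf|^2$ as required. Further,
$$t^{-1}(\LL_Gf)'=i\sum_ge^{it\phi_g}\phi_g'\xi_g+t^{-1}\sum_ge^{it\phi_g}\xi_g'.$$
The first sum is again estimated by \eqref{ampl}, since $|\phi_g'|,|\phi_g''|\le1$. By Cauchy's inequality and $|G|\le M^2$, the second term has mean square at most $M^{2\eta}\|f\|_t^2$. This proves \eqref{window}.

Cut $[1,n]$ into intervals of this kind, followed by one interval $I_*$ with $B_{I_*}<|t|^{1/2}$. If $T_0$ is large, the constant in \eqref{window} is at most $M^\eta$. For the last interval we use the trivial bound
$$|(\LL_{\Omega_{I_*}}f)(0)|\le B_{I_*}^2\max|f|\ll|t|B_{I_*}\|f\|_t.$$
Since $\|f_0\|_t\le q$, we get $|(\LL_\Omega f_0)(0)|\ll q|t|B_{[1,n]}^{1+3\eta}$. The lemma follows from \eqref{total}.
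\end{proof}

\begin{Le}\label{smallt}
If $q_0=q_0(A,\ell,\eta)$ is large enough, then for $|t|\le2T_0$
$$\sum_{q\le N^{2/5}}\sums_a|T^\sharp(a,q;t)|^2\ll N^{8/5+O(\eta)}|\Omega|^{-1}.$$
\end{Le}
\begin{proof}
It suffices to treat a range $Q\le q<2Q$ with $Q\le N^{2/5}$. Cut $[1,n]$ into three consecutive intervals, possibly empty, so that
$$B_{I_1}\asymp Q^2,\qquad B_{I_2}\ll N^{1+2\eta}Q^{-5/2},\qquad \sqrt Q\ll B_{I_3}\le\sqrt Q.$$
Put $f^{(q)}=\LL_{\Omega_{I_1}}(1-\Pi)f_0=(1-\Pi)\LL_{\Omega_{I_1}}f_0$. The points $y/q$ of $\rr^2/\Z^2$ are $(2Q)^{-2}$-separated. So \eqref{link} and \eqref{sieve}, applied for each $z$ on the boundary circle, give
$$\sum_{Q\le q<2Q}\|f^{(q)}\|_*^2\ll Q^4|\Omega_{I_1}|.$$

Now cut $I_2$ into intervals $I$ with $M_0\le B_I\le M_1=4(A+1)^\ell M_0$, and a remainder of bounded length. Take $q_0\ge M_1^{1/\eta}$. By Lemmas \ref{block}, \ref{proj} and \ref{hardy}, the operator $\LL_{\Omega_I}$ multiplies $\|\cdot\|_*^2$ by at most $CB_I^{8/5+O(\eta)}|\Omega_I|$, where $C$ depends only on $A,\eta,T_0$. We choose $M_0$ with $M_0^\eta\ge C$. The remainder costs a bounded factor. Thus
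$$\|\LL_{\Omega_{I_2}}f^{(q)}\|_*^2\ll B_{I_2}^{8/5+O(\eta)}|\Omega_{I_2}|\,\|f^{(q)}\|_*^2.$$
Finally,
$$|\Omega|\,T^\sharp(a,q;t)=\sum_{v\in\Omega_{I_3}}\cn v^{it}\,(\LL_{\Omega_{I_2}}f^{(q)})(g_v0)(ay_v).$$
Cauchy's inequality, \eqref{inj} and \eqref{eval} give
$$|\Omega|^2\sums_a|T^\sharp(a,q;t)|^2\ll|\Omega_{I_3}|\,\|\LL_{\Omega_{I_2}}f^{(q)}\|_*^2.$$
Combine the three estimates. The powers of $Q$ cancel, because $Q^4(Q^{-5/2})^{8/5}=1$.
\end{proof}

\section{Estimates of integrals of $|S_N(\theta)|^2$}
Fix a smooth function $W$, compactly supported in $(0,\infty)$ and equal to $1$ on $[1/2,1]$. Put
$$S_N(\theta)=\Ex W(d/N)e(\theta d).$$
For $H\le N^{2/5}$, the \emph{major arcs} consist of the points $\theta=a/q+K/N$ with $(a,q)=1$ and $q\KK\le H$. They are disjoint modulo $1$. Let $\mathfrak m(H)$ be their complement. By Dirichlet's theorem, each $\theta\in\mathfrak m(H)$ has such a representation with
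\begin{equation}\label{dirichlet}
H<q\KK\le\sqrt N.
\end{equation}
On $\mathfrak m(H)$ we remove the weight by the formula
\begin{equation}\label{unweight}
S_N(\theta)=\int\widehat W(s)S(\theta+s/N)\,ds,\qquad S(\theta)=\Ex e(\theta d).
\end{equation}

\begin{Le}\label{minor}
One has $\displaystyle N\int_{\mathfrak m(N^{2/5})}|S_N(\theta)|^2d\theta\ll N^{8/5+O(\eta)}|\Omega|^{-1}$.
\end{Le}
\begin{proof}
The range $|s|>N^\eta$ in \eqref{unweight} is negligible. So it suffices to integrate $|S|^2$ over the set $\mathfrak m'$ of points $a/q+K/N$ with $N^{2/5-\eta}\ll q\KK\ll N^{1/2+\eta}$.

Write $\Omega=\Omega_I\Omega_J$, where $L=B_J\asymp N^{1/4-\eta}$. Then $M=B_I$ satisfies $N^{3/4+\eta}\ll M\ll N^{3/4+3\eta}$. By Cauchy's inequality,
$$|S(\theta)|^2\le\mathbf E_{v\in\Omega_J}\bigl|\mathbf E_{u\in\Omega_I}e(x_u\,\theta y_v)\bigr|^2.$$
We apply \eqref{sieve} to the image $\nu$ of the measure $N\,d\theta\,d\Pb(v)$ on $\mathfrak m'\times\Omega_J$ under the map $(\theta,v)\mapsto\theta y_v$.

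Fix a square of side $1/M$ and one pair $(\theta,v)$ mapped into it. Let $(\theta',v')$ be any other such pair, and $\Delta=\det(y_v,y_{v'})$. Then $\theta y_v-\theta'y_{v'}\in\Z^2+O(1/M)$. Taking the determinant with $y_{v'}$ gives
$$\frac{a\Delta}q+\frac{K\Delta}N\in\Z+O(L/M).$$
Both $K\Delta/N$ and $L/M$ are $o(1/q)$. Hence $q\mid\Delta$, and then $|\Delta|\ll L^2/\KK$. So $y_{v'}$ lies in a lattice of covolume $q$, and in a symmetric convex set of area $\ll L^{2+\eta}/\KK$. By Lemma \ref{lattice}(i) there are $\ll N^{1/10+O(\eta)}$ possible $v'$.

For each of them the possible $\theta'$ have measure $\ll1/(M|y_{v'}|)\ll N^{-1+O(\eta)}$, because $y_{v'}$ is primitive and $|y_{v'}|=o(M)$. The square therefore has mass $\ll N^{1/10+O(\eta)}|\Omega_J|^{-1}$. Multiplying by $M^2|\Omega_I|^{-1}$ gives the lemma.
\end{proof}

\begin{Le}\label{criterion}
Let $H=N^{\eta_0}$ with fixed $0<\eta_0\le2/5$, and let $q_0$ be fixed. Suppose that each of the quantities
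\begin{equation}\label{three}
N\int_{\mathfrak m(H)}|S_N|^2d\theta,\qquad\frac{H^3N^{2+15\eta}}{|\Omega|^2},\qquad\max_{|t|\le2T_0}\sum_{q\le H}\sums_a|T^\sharp(a,q;t)|^2
\end{equation}
is $O(N^{-c})$. Then, for some $c'>0$, all but $O(N^{1-c'})$ of the integers in $[N/2,N]$ that lie in a given frequent class modulo $Q_0$ are continuants of words from $\Omega$.
\end{Le}
\begin{proof}
\emph{1. Splitting the major arcs.} Write $W(s)e(Ks)=\int w_K(t)s^{it}dt$. Integration by parts gives $w_K(t)\ll_k(\KK/|t|)^k$ for every $k$. Two applications of Plancherel's theorem show that the map $h\mapsto\int w_K(t)h(t)dt$ is bounded from $L^2(dt)$ to $L^2(dK)$.

Let $\psi$ be smooth and even, equal to $1$ on $[-T_0,T_0]$ and supported in $[-2T_0,2T_0]$. Then $S_N(a/q+K/N)=S_1+S_2+S_3$, where
\begin{align*}
S_1&=\int w_K(t)(1-\psi(t))N^{-it}\,T(a,q;t)\,dt,\\
S_2&=\int w_K(t)\psi(t)N^{-it}\,T^\sharp(a,q;t)\,dt,\\
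S_3&=\Ex k_q(ay_w)V_K(\log(d/N)),\qquad V_K(u)=\int w_K(t)\psi(t)e^{itu}dt.
\end{align*}
In $S_1$ the range $|t|>N^\eta H/q$ is negligible. By Lemma \ref{larget},
$$\sum_{q\le H}\sums_a\int_{|K|\le H/q}|S_1|^2dK\ll\sum_{q\le H}q^2\Bigl(\frac{N^\eta H}q\Bigr)^3\frac{N^{2+11\eta}}{|\Omega|^2}\ll N^{-c}.$$
The same expression for $S_2$ is bounded by the third quantity in \eqref{three}.

\emph{2. The main term.} Put $\phi(u)=\frac1{2\pi}\int\psi(t)e^{itu}dt$. Then
\begin{equation}\label{VK}
V_K(u)=\int W(s)\phi(u-\log s)e(Ks)\frac{ds}s\ll\KK^{-2}(1+|u|)^{-2},
\end{equation}
and so $S_3\ll q^{-2}\KK^{-2}$ by \eqref{kq}. For integers $m\in[N/2,N]$ we have
$$N\,\Pb(d=m)=N\int_0^1S_N(\theta)e(-m\theta)d\theta.$$
In this integral we discard $\mathfrak m(H)$, the terms $S_1,S_2$, and the terms $S_3$ with $q_2>\sqrt H$ (in the notation of Lemma \ref{proj}). By Bessel's inequality, the error has mean square $O(N^{-c})$ in $m$. In the remaining terms we extend the integration to all real $K$, with an error $O(H^{-1/2}\log N)$. Fourier inversion in \eqref{VK} and formula \eqref{kq} now give, for $m\equiv r\pmod{Q_0}$, the main term
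$$\frac Nm\,h_r\Bigl(\log\frac mN\Bigr)\sum_{q_2\le\sqrt H}\ \prod_{p\mid q_2}\frac{-c_p(m)}{p^2-1},\qquad h_r(u)=Q_0\,\Ex\mathbf 1_{d\equiv r}\,\phi\Bigl(\log\frac dN-u\Bigr).$$
Here we used $\sum_{q_1\mid Q_0}c_{q_1}(d-m)=Q_0\mathbf 1_{d\equiv m}$. By the divisor bound, the sum over $q_2$ differs by $O(H^{-1/3})$ from
$$\mathfrak S(m)=\prod_{p\nmid Q_0}\Bigl(1-\frac{c_p(m)}{p^2-1}\Bigr)\ge\frac{\varphi(m)}m\gg\frac1{\log N}.$$
Hence, for some $c_1>0$,
\begin{equation}\label{variance}
\sum_{\substack{N/2\le m\le N\\ m\equiv r\ (Q_0)}}\Bigl|N\,\Pb(d=m)-\frac Nm\mathfrak S(m)h_r\Bigl(\log\frac mN\Bigr)\Bigr|^2\ll N^{1-c_1}.
\end{equation}

\emph{3. The main term is rarely small.} The function $h_r$ is entire. By the definition of $p_0$, it is $O(p_0)$ in any fixed horizontal strip. Let $r$ be frequent. Put $\phi_0(u)=(\sin\lambda u/\lambda u)^2$ with a small constant $\lambda$. Then $\phi*\phi_0=\phi_0$, and so
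$$\int h_r(u)\phi_0(u)du=Q_0\,\Ex\mathbf 1_{d\equiv r}\,\phi_0(\log(d/N))\gg p_0.$$
It follows that $|h_r(u_0)|\gg p_0$ for some real $u_0=O(1)$.

Take a disc centred at $u_0$ of large bounded radius. By Jensen's formula, $h_r$ has $O(1)$ zeros $z_i$ in it. Dividing by their Blaschke product and applying Harnack's inequality, we find that $|h_r(u)|\gg p_0\prod_i|u-z_i|$ on $[-\log2,0]$. Thus $|h_r(u)|\ge N^{-c_1/4}$ outside $O(1)$ intervals of total length $O(N^{-c})$.

If $\log(m/N)$ is outside these intervals and $\Pb(d=m)=0$, then $m$ contributes $\gg N^{-c_1/2}(\log N)^{-2}$ to \eqref{variance}. There are $O(N^{1-c_1/3})$ such $m$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}
We may assume that $N$ is large. Let $\eta$ be small in terms of $\epsilon$. Cut each word counted by $F(N)$ into blocks and discard the incomplete last block. This identifies only boundedly many words. By \eqref{cont} there are at most $2\ell^{-1}\log_2N$ blocks.

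For each block $u$ record the state reached after it, the integer $[\log_2\cn u]$, and the number of occurrences of each digit. The number of possible records is at most
$$R(\ell\log_2(A+1)+1)(\ell+1)^A\le2^{\eta\ell/2}$$
if $\ell$ is large. So there are $\ll N^\eta$ sequences of records, and one of them belongs to $\gg N^{8/5+\epsilon-\eta}$ words. Let $\Omega_j$ be the set of $j$-th blocks of these words. This defines an ensemble. All its words are admissible, pass through the same states at the ends of the blocks, and are rearrangements of one another.

By \eqref{size}, $\prod B_j\le N^{1+2\eta}$. Delete factors $\Omega_j$ from the end until $\prod B_j\le N$. This divides the number of words by $O(N^{4\eta})$. Now let $Y\le N$ satisfy $\Pb(Y<d\le2Y)=p_0$. Since all the alphabets are nonempty, there is an admissible continuation $z$, made of whole blocks, with $\cn z\asymp N/Y$. Append its blocks as one-element factors. By \eqref{cont}, every continuant is multiplied by a number between $\cn z$ and $2\cn z$. The resulting ensemble therefore has size $N$, and
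\begin{equation}\label{big}
|\Omega|\gg N^{8/5+\epsilon-5\eta}.
\end{equation}

Take $H=N^{2/5}$, and take $q_0$ from Lemma \ref{smallt}. By \eqref{big} and Lemmas \ref{minor} and \ref{smallt}, the first and third quantities in \eqref{three} are $\ll N^{-\epsilon+O(\eta)}$. The second is $\ll N^{-2\epsilon+O(\eta)}$. Applying Lemma \ref{criterion} to a frequent class completes the proof. \qed

\section{Prescribed partial quotients}
In this section the restrictions are those of Theorem \ref{second}, and $\delta=\delta_\A>3/4$.

\begin{Le}\label{classes}
Let $1,2\in\A$ and $|\PP|\le\log N/(3\log(A+1))$. Let $\Omega$ be an ensemble of admissible words of size $N$, and let $r$ be any class modulo a fixed $Q_0$. One can replace $O(1)$ of the factors $\Omega_j$ by single admissible blocks so that the new ensemble has size $N$ and $r$ is frequent.
\end{Le}
\begin{proof}
We have $n\ell\log(A+1)\ge\log N-O(1)$. At most $2|\PP|/\ell\le\frac23n+O(1)$ of the $n$ blocks fail to contain two adjacent positions outside $\PP$. Choose $Q_0^3$ indices $j$ for which such positions exist, and let $\Gamma_j$ be the set of all admissible $j$-th blocks.

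Varying the two adjacent digits in $\{1,2\}$ shows that $\Gamma_j\Gamma_j^{-1}$ contains a simultaneous conjugate of the pair
$$g_{(2)}g_{(1)}^{-1}=U^t,\qquad g_{(1,2)}g_{(1,1)}^{-1}=U^tU(U^t)^{-1}.$$
So it generates $SL_2(\Z)$. Hence $|X\Gamma_j|>|X|$ for every nonempty proper subset $X$ of $SL_2(\Z/Q_0)$. Consequently, for each $w\in\Omega$ the chosen blocks can be altered so that $g_w$ becomes any given element of $SL_2(\Z/Q_0)$. In particular we can make the continuant congruent to $r$.

There are $O(1)$ possible alterations, so one of them serves a positive proportion of the words with $d\asymp N$. We use this one. Every continuant changes by a bounded factor, and hence so does $p_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second} in the range \eqref{kappa}]
Take a word over $\A$ and overwrite its digits in the positions $\PP$. The continuant grows by a factor at most $A^{|\PP|}$, and at most $A^{|\PP|}$ words have the same image. By \eqref{hensley}, $F(X)\gg X^{2\delta}A^{-3|\PP|}$ for $X\ge\sqrt N$.

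So for small $\epsilon$, condition \eqref{cond} holds at every $X\in[N^{1-\epsilon},N]$, and so does the condition on $|\PP|$ in Lemma \ref{classes}. The first assertion follows from Theorem \ref{main}. For the second, apply Lemma \ref{classes} to the ensemble of \S\ref{proofmain}, for each class $r$ and each dyadic $X$. This preserves \eqref{big}, and $Q_0$ depends only on $A,\ell,\eta$. So Lemma \ref{criterion} applies as before.
\end{proof}

For $\delta>3/4$ we use a more regular ensemble. Let $\eta$ be small in terms of $\delta-3/4$. By \eqref{hensley} and the pigeonhole principle, there are arbitrarily large $B$ and even $\ell$, and a set $G$ of words of length $\ell$ over $\A$ with continuants in $[B/4,B/2]$, such that $|G|\ge B^{2\delta-\eta}$. Fix them. The constant $\kappa$ will be chosen last, and the constants in $O(\kappa)$ do not depend on it.

Put $\Omega_j=G$ if the $j$-th block does not meet $\PP$. Otherwise let $\Omega_j$ be a single admissible block. Choose the number of factors so that $\Ex\log d=(1-\kappa)\log N+O(1)$. Changing one block changes $\log d$ by $O(1)$. By the bounded differences inequality, the maximum defining $p_0\gg1/\log N$ is therefore attained at some $Y=N^{1-\kappa+o(1)}$. Append single blocks as in \S\ref{proofmain}. We obtain an ensemble of size $N$ in which all but $O(\kappa\log N)$ factors are equal to $G$; we call the other factors \emph{exceptional}. For every interval $I$,
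\begin{equation}\label{regular}
|\Omega_I|\ge B_I^{2\delta-\eta}N^{-O(\kappa)}.
\end{equation}

\begin{Le}\label{gap}
There are $q_0$ and $c_2>0$, independent of $\kappa$, such that for $|t|\le2T_0$
$$\sums_a|T^\sharp(a,q;t)|^2\ll q^2N^{-c_2+O(\kappa)}.$$
\end{Le}
\begin{proof}
By \eqref{haag} and Kesten's criterion, the group $\Lambda$ generated by $GG^{-1}$ is not amenable. So it is Zariski dense in $SL_2$. By strong approximation \cite{Wei}, there is $q_1$ such that $\Lambda$ modulo $q$ contains all matrices congruent to $1$ modulo $(q,q_1)$, for every $q$. By \cite{BV}, the Cayley graphs of $\Lambda$ modulo $q$ with respect to $GG^{-1}$ form a family of expanders as $q$ runs over all integers. Hence there is $\vartheta\in(0,1)$ such that $\|\mathbf E_{g\in G}\pi(g)\|\le\vartheta$ for every irreducible $\pi$ whose level does not divide $q_1$.

Let $T=\mathbf E_{g\in G^s}\,\omega_g\pi(g)$, where $|\omega_g|\le1$ and $\pi$ has level $q$. The right side of \eqref{trace} is the trace, in the regular representation, of the corresponding operator with all $\omega_g=1$. Therefore
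$$\dim\pi\cdot\|T\|^{2k}\le q_1^3+q^3\vartheta^{2sk}.$$
For large $q$ choose $k$ with $q^{-4}\le\vartheta^{2sk}\le q^{-3}$. By Lemma \ref{dim}, $\|T\|^{2k}\le q^{-1/2}$, and so $\|T\|\le\vartheta^{s/8}$.

Fix $s$ with $3e^{\pi T_0}\vartheta^{s/8}\le1/2$, and then a large $q_0$. Group the factors of $\Omega$ into runs of length $s$. By Lemmas \ref{proj} and \ref{hardy}, the operator $|\Omega_I|^{-1}\LL_{\Omega_I}$ of a run has norm at most $1/2$ on $\HH_q^\sharp$-valued functions if the run has no exceptional factor. In every case its norm is $O(1)$. There are $\asymp\log N$ runs, and $\|(1-\Pi)f_0\|_*\le q$.
\end{proof}

\begin{Le}\label{minor2}
Let $Q,K_0\ge1$ and $N^{\eta_0}\ll H_1=QK_0\le\sqrt N$, where $\eta_0>0$ is fixed. Then
$$\sum_{Q\le q<2Q}\sums_a\int_{K_0\le\KK<2K_0}\Bigl|S_N\Bigl(\frac aq+\frac KN\Bigr)\Bigr|^2dK\ll H_1^{3-4\delta+O(\eta)}N^{O(\kappa)}.$$
\end{Le}
\begin{proof}
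Cut $[1,n]$ into four consecutive intervals, possibly empty, with
$$M=B_{I_1}\asymp Q^{3/2}K_0,\qquad B_{I_2}\asymp\sqrt{K_0},\qquad\sqrt Q\ll B_{I_4}\le\sqrt Q.$$
Write $w=uv$ with $u\in\Omega_{I_1}$ and $v=v_2v_3v_4$, $v_i\in\Omega_{I_i}$. Only the $v$ with $N/M\ll\cn v\ll N/M^{1-\eta}$ contribute to $S_N$. We keep only these $v$, and then apply \eqref{unweight}, where $|s|>H_1^\eta$ is negligible. It remains to estimate the restricted sum $S$ over the range $K_0H_1^{-\eta}\ll\KK\ll K_0H_1^\eta$.

\emph{1. A height function.} Let $P=y/q$, where $y$ is primitive modulo $q$. Let $\lambda(P)$ be the length of a shortest nonzero vector of the lattice $\Z y+q\Z^2$, which has covolume $q$. Put $\chi(P)=\sqrt q/\lambda(P)\gg1$. We claim that
\begin{equation}\label{height}
\mathbf E_v\,\chi(y_v/q)\ll Q^\eta N^{O(\kappa)}.
\end{equation}
First, $\lambda(y_{v_4}/q)\ge\min\{|y_{v_4}|,q/|y_{v_4}|\}$, and so $\chi(y_{v_4}/q)\ll Q^\eta$. We now multiply on the left by the remaining blocks, one at a time. An exceptional block multiplies $\chi$ by $O(1)$. If $\chi(P)>2B$, every $g\in G$ takes a shortest vector to a shortest vector. Lemma \ref{lattice}(ii) then gives $\mathbf E_{g\in G}\chi(gP)\ll\chi(P)B\log B/|G|$, which is at most $\chi(P)/2$ for large $B$. So in all cases $\mathbf E_{g\in G}\chi(gP)\le\chi(P)/2+4B^2$, and \eqref{height} follows.

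Next, consider the points $P$ with denominators in $[Q,2Q)$ which lie in a square of side $Q^{-3/2}/4$. For them
\begin{equation}\label{cluster}
\sum_P\chi(P)^{-1}\ll1.
\end{equation}
Indeed, they are collinear, because a triangle with such vertices has area at least $1/(16Q^3)$. For two of them, $qq'(P-P')$ is a nonzero vector of the lattice attached to $P$, so $|P-P'|\ge\lambda(P)/(4Q^2)$. Hence $\sum\lambda(P)\ll\sqrt Q$, which is \eqref{cluster}.

\emph{2. The large sieve.} Put $P=ay_v/q$, so that $\chi(P)=\chi(y_v/q)$. By Cauchy's inequality and \eqref{height},
$$\Bigl|S\Bigl(\frac aq+\frac KN\Bigr)\Bigr|^2\ll Q^\eta N^{O(\kappa)}\,\mathbf E_v\,\chi(P)^{-1}\Bigl|\mathbf E_u\,e\Bigl(x_u\Bigl(P+\frac{Ky_v}N\Bigr)\Bigr)\Bigr|^2,$$
where $v$ is restricted as above. Sum over $q,a$ and integrate over $K$. We apply \eqref{sieve}, and so must bound the mass of the condition
\begin{equation}\label{box}
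P+Ky_v/N=\xi+O(1/M).
\end{equation}
Here $\xi\in\rr^2$ is fixed and $P$ is suitably lifted to $\rr^2$. The point $P$ lies within $O(H_1^{O(\eta)}Q^{-3/2})$ of $\xi$. By \eqref{cluster}, the sum of $\chi(P)^{-1}$ over all such points is $\ll H_1^{O(\eta)}$.

Fix $P$, and with it $q$. If $K_0\ge H_1^{2\eta}$, then $|K|\gg K_0H_1^{-\eta}$, and \eqref{box} determines the slope $g_v0$ of $y_v$ up to $O(H_1^\eta/K_0)$. This slope lies in $g_{v_2}[0,1]$. These intervals do not overlap and have length $\gg1/K_0$. So there are $\ll H_1^{O(\eta)}$ possible $v_2$; if $K_0<H_1^{2\eta}$, this is trivially true. Given $v_2$ and $v_3$, both $v_4$ and $a$ are determined by \eqref{inj}. Then $K$ is confined to an interval of length $O(1)$.

The mass is therefore $\ll H_1^{O(\eta)}|\Omega_{I_2}|^{-1}|\Omega_{I_4}|^{-1}$. By \eqref{sieve} and \eqref{regular}, the quantity in the lemma is
$$\ll\frac{H_1^{O(\eta)}N^{O(\kappa)}M^2}{|\Omega_{I_1}||\Omega_{I_2}||\Omega_{I_4}|}\ll H_1^{O(\eta)}N^{O(\kappa)}Q^{3-4\delta}K_0^{2-3\delta}.$$
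It remains to note that $2-3\delta\le3-4\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second} for $\delta>3/4$]
Take $q_0$ from Lemma \ref{gap}. Put $\eta_0=\min\{c_2/6,1/10\}$ and $H=N^{\eta_0}$. We check the three quantities in \eqref{three}. By \eqref{dirichlet} and Lemma \ref{minor2}, the first is $\ll N^{-\eta_0(4\delta-3)/2+O(\kappa)}$. By \eqref{regular}, the second is $\ll N^{-1/2+O(\kappa)}$. By Lemma \ref{gap}, the third is $\ll N^{-c_2/2+O(\kappa)}$. So for small $\kappa$, Lemma \ref{criterion} applies and gives $\#\D(N)\gg N$.

If $1,2\in\A$, Lemma \ref{classes} makes any given class modulo $Q_0$ frequent, at the cost of $O(1)$ further exceptional factors. So all but $O(N^{1-c})$ integers of $[N/2,N]$ lie in $\D(N)$. After halving $\kappa$, the same argument applies at every dyadic scale between $\sqrt N$ and $N$. This completes the proof.
\end{proof}

\end{document}
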